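\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\begin{document}
\begin{center}
{\Large Separation of Variables and Einstein Submanifolds\\ of Projective Space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A compact complex submanifold of $\PP^N$ whose induced metric is Einstein
is conjectured to be homogeneous. The conjecture is proved here for toric
manifolds of every dimension and for all manifolds of dimension at most
three, with no restriction on the codimension. The derivatives of a
potential and the metric tensor are continued to
rational objects on $M\times\bar M$, and the manifold $M$ is recognized
from their poles.
\end{abstract}

{\bf Introduction}

A K\"ahler metric on a complex manifold $M$ is called {\it projectively
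induced} if it is the pull-back of the Fubini--Study metric under a
holomorphic immersion $M\to\PP^N$ with $N$ finite. A {\it flag manifold}
is a quotient of a complex semisimple group by a parabolic subgroup. Every
flag manifold has a homogeneous K\"ahler--Einstein metric, and a suitable
multiple of this metric is projectively induced (see [18]).

It is conjectured that there are no other compact examples: a compact
manifold with a projectively induced K\"ahler--Einstein metric should be a
flag manifold (for the history see [13]). The problem goes back to the
work of Calabi [4], whose results cover the case of curves. It was solved
for hypersurfaces by Smyth [17] and Chern [5], in codimension two by
Tsukada [19], and for complete intersections by Hano [8]. Hulin [10] proved
that the Einstein constant is always positive.

For toric manifolds the conjecture predicts a product of projective
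spaces. This was verified up to dimension four by Arezzo, Loi and Zuddas
[1], and up to dimension six by Manno and Salis [14]. Di Scala and Sombra
[6] excluded several infinite families. They relaxed the Einstein equation
to a condition that is inherited by the faces of the moment polytope, and
we use the same reduction in Section 3. As far as we know, all earlier
results in dimensions two and three require an assumption on the
codimension, on the equations of $M$, or on its symmetries.

The functions we study also appear where Karabegov [12] identified the
Fedosov star-product of Wick type. He introduced a Fock bundle with a
connection whose curvature is scalar and given by the K\"ahler form. The
derivatives $\p\Phi/\p\bar z^l$ of a potential extend to sections of this
bundle which are flat in the holomorphic directions and affine along the
fibres. Thus, once the antiholomorphic variables are frozen, these
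derivatives are coordinates on the Fock space, and the curvature is their
Jacobi matrix. Near a point they are, up to an affine change, the
coordinates of Bochner [3], which were applied to our problem in [10]. For
a projectively induced metric they are rational functions of both groups
of variables. No formal parameter is then needed, and one can ask for the
poles of the curvature.

The goal of this paper is to determine the orders of these poles and to
read off $M$ from them. We prove the toric conjecture in all dimensions,
and the general conjecture in dimension at most three. The non-toric case
in dimension four and higher is not settled here.

\medskip
{\bf 1. The Fock coordinates of a projective manifold}

Let $M$ be a compact connected complex manifold of dimension $n$ with a
holomorphic immersion into $\PP^N$. Let $L$ be the pull-back of $\OO(1)$,
which is ample, and let $s_0,\dots,s_N$ be the sections of $L$ given by
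unitary homogeneous coordinates. Denote by $\bar M$ the manifold $M$ with
the opposite complex structure. We write $z^k$ and $w^l$ for local
holomorphic coordinates on $M$ and on $\bar M$. The two manifolds have the
same subvarieties, and numerical classes are always taken in $M$.

The kernel
$$
F(z,w)=\sum_{\alpha=0}^N s_\alpha(z)\overline{s_\alpha(w)}
$$
is a holomorphic section of $L\boxtimes\bar L$ on $M\times\bar M$. Its
divisor $D$ does not meet the diagonal. In particular,
\begin{equation}
A\times B\subset D\quad\Longrightarrow\quad A\cap B=\emptyset .
\end{equation}
In local trivializations of $L$ and $\bar L$ put
$$
\Phi=\log F,\qquad Q_l=\frac{\p\Phi}{\p w^l},\qquad
g_{kl}=\frac{\p Q_l}{\p z^k}.
$$
On the diagonal $g$ is the induced metric. There, if the formal parameter
is set to one, $Q_l+g_{kl}\zeta^k$ are the flat sections of [12,
Proposition 5], and $g$ gives the scalar curvature of [12, Proposition 2].
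We call $Q_l(\cdot,w)$ the {\it Fock coordinates} and $g$ the {\it
curvature}. The curvature is a rational tensor on $M\times\bar M$, regular
outside $D$, and $\det g$ is a rational section of $K_M\boxtimes K_{\bar
M}$.

More generally, let $X,X'$ be connected projective manifolds and let
$U\neq0$ be a rational section of a line bundle $E\boxtimes E'$ on
$X\times X'$. Put $g(U)=(\p^2\log U/\p z^k\p w^l)$. This does not depend
on the trivializations of $E$ and $E'$. Call a prime divisor of $X\times
X'$ {\it split} if it has the form $S\times X'$ or $X\times S'$.

{\bf Lemma 1.} {\it The tensor $g(U)$ has a double pole along each
non-split component of ${\rm div}\,U$. If $\sum c_jg(U_j)=0$ with real
$c_j$, then all components of $\sum c_j\,{\rm div}\,U_j$ are split. In
particular, if the $U_j$ are holomorphic and $c_j>0$, then all components
of each ${\rm div}\,U_j$ are split.}

{\it Proof.} Let $t$ be a local equation of a non-split prime divisor. At
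a generic point of it both partial differentials $d_zt$ and $d_wt$ are
non-zero. If $U$ has order $a$ along this divisor, then
$g(U)=-a\,t^{-2}d_zt\otimes d_wt+O(t^{-1})$. $\Box$

We call the immersed manifold $M$ {\it admissible} if $\det g$ has no
zeros outside $D$. This means that the Fock coordinates are local
coordinates wherever they are defined.

{\bf Proposition 1.} {\it If the induced metric is Einstein with constant
$\lambda$, then ${\rm div}(\det g)=-\lambda D$ and $\lambda>0$. Thus $M$
is an admissible Fano manifold.}

{\it Proof.} The Einstein equation says that $g(\det g)+\lambda g(F)=0$ on
the diagonal. The diagonal is totally real of maximal dimension, so the
equation holds everywhere. Every split divisor meets the diagonal, while
$D$ and ${\rm div}(\det g)$ do not. Lemma 1 gives the first assertion.

For the second we follow [10]. Fix $w$. If $\lambda\le0$, the form
$dQ_1\wedge\dots\wedge dQ_n=\det g\,dz^1\wedge\dots\wedge dz^n$ is
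holomorphic on $M$, so it is square integrable. But $Q(\cdot,w)$ is a
dominant rational map to $\mathbb{C}^n$, which has infinite volume. $\Box$

\medskip
{\bf 2. The poles of the curvature}

In this section $M$ is admissible and $H^1(M,\OO)=0$. Write
$$
D=\sum a_iD_i,\qquad {\rm div}(\det g)=-\sum m_iD_i,
$$
where the $D_i$ are distinct prime divisors, $a_i>0$ and
$m_i\in\mathbb{Z}$. None of the $D_i$ is split. In the Einstein case
$m_i=\lambda a_i\ge1$.

Since $H^1(M,\OO)=0$, the divisor $D_i$ is defined by a section $F_i$ of a
bundle $H_i\boxtimes\bar H_i'$. This section has no zeros on the diagonal.
Hence $c_1(H_i)=c_1(H_i')$, so $H_i'=H_i$. For the same reason $H_i$ is
generated by the sections $F_i(\cdot,w)$. In additive notation,
\begin{equation}
L=\sum a_iH_i,\qquad -K_M=\sum m_iH_i .
\end{equation}
Let $f_i:M\to N_i$ be the morphism with connected fibres onto a normal
variety defined by $H_i$, and put $d_i=\dim N_i\ge1$. The section $F_i$ is
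pulled back from $N_i\times\bar N_i$, where it defines a non-split prime
divisor $D_i'$. We call $D_i^z=\{w\,|\,(z,w)\in D_i\}$ a {\it slice} of
$D_i$. It is a divisor of class $H_i$ and depends only on $f_i(z)$. All
statements below have mirror versions with $z$ and $w$ exchanged, and we
use these without comment.

{\bf Lemma 2.} {\it Let $S$ be a component of a generic slice of $D_i$.
Then $H_i$ is numerically a positive multiple of $S$. An irreducible
subvariety $C$ disjoint from $S$ is mapped by $f_i$ to a point. This
applies in particular if $C\times S\subset D_i$.}

{\it Proof.} As $D_i$ is irreducible, monodromy permutes the components of
a generic slice transitively, so they are all homologous. Hence $H_i$ has
degree zero on every curve disjoint from $S$. The last assertion follows
from (1). $\Box$

Let $q=(z,w)$ be a generic point of $D_i$ and $t$ a local equation of
$D_i$. Denote by $T'\subset T_zM$ and $T''\subset T_w\bar M$ the kernels of
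$d_zt$ and $d_wt$. The matrix $(\p^2t/\p z^k\p w^l)$ defines the {\it Levi
form} $\Lambda:T'\times T''\to\mathbb{C}$, which depends on $t$ only through
a non-zero factor. Let $r_i$ be its rank. The products in the next lemma
are analogous to the contact loci of projective duality. We call them {\it
leaves}.

{\bf Lemma 3.} {\it Through $q$ there passes a product $A\times B\subset
D_i$ of irreducible subvarieties of dimension $n-1-r_i$, tangent to the
left and right kernels of $\Lambda$. One has $r_i\le d_i-1$, and in the
case of equality $A$ and $B$ are fibres of $f_i$. Moreover, $r_i=0$ if and
only if $d_i=1$.}

{\it Proof.} The form $\theta=d_zt$ on $D_i$ has kernel $T'\oplus T''$, on
which $d\theta$ is given by $\Lambda$ up to sign. So the characteristic
distribution of $\theta$ is the sum of the two kernels of $\Lambda$. It is
integrable, and $\ker\theta$ descends to a contact structure on the local
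space of its integral manifolds. The projections of an integral manifold to
$M$ and $\bar M$ have constant rank $n-1-r_i$. Therefore it is locally a
product $A\times B$. The factor $A\times\{w\}$ is open in a fibre of the
rational map $(z,w)\mapsto(w,T'')$ from $D_i$ to $\PP(T^*\bar M)$. Hence
$A$ is algebraic, and so is $B$. We pass to the Zariski closures.

Since $F_i$ is a pull-back, the tangent spaces to the fibres of $f_i$ lie
in the kernels of $\Lambda$. This gives the second assertion. If $r_i=0$,
then $A$ and $B$ are divisors, and $B$ is a component of $D_i^z$. By Lemma
2, $f_i$ contracts the divisor $A$, which passes through a generic point.
So $d_i=1$. $\Box$

Let $X$ be a local holomorphic vector field along $A$ with $X(z)\notin
T'$. On the leaf near $q$ put
\begin{equation}
U=(XF_i)^{a_i}\prod_{j\ne i}F_j^{a_j},\qquad \phi=g(U).
\end{equation}
If $r_i=d_i-1$, then $XF_i$ depends only on the point of $A$ in a
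trivialization pulled back from $N_i\times\bar N_i$. In that case this
factor can be omitted.

{\bf Proposition 2.} {\it One has $m_i\le r_i+2$. Equality holds if and
only if $\phi$ is nondegenerate at $q$. In particular, $m_i=n+1$ if
$r_i=n-1$.}

{\it Proof.} Write $a=a_i$, $r=r_i$ and $\Phi=a\log t+\psi$, with $\psi$
holomorphic near $q$. Choose coordinates $(z^1,z',\zeta)$ and
$(w^1,w',\xi)$ centred at $q$, where $z'$ and $w'$ have $r$ components,
such that
$$
A=\{z^1=z'=0\},\qquad B=\{w^1=w'=0\},\qquad \p/\p z^1=X\ \mbox{along }A.
$$
After rescaling $t$ we may also assume that $dt=dz^1+dw^1$ at $q$. The
$(z',w')$-block $\Lambda'$ of $\Lambda$ is invertible, and the other blocks
vanish.

Evaluate
$$
g_{kl}=a\left(\frac{t_{kl}}{t}-\frac{t_kt_l}{t^2}\right)+\psi_{kl}
$$
at the point where $z^1=\eps$ and all other coordinates vanish. The corner
entry is $-a\eps^{-2}+O(\eps^{-1})$. The other entries of the first row and
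column are $O(\eps^{-1})$. The remaining ones are
$a\Lambda_{kl}\eps^{-1}+O(1)$.

Two blocks can be described more precisely. On $\{z'=0\}\times B$ the
function $t$ is $z^1$ times a unit. So $\Phi-a\log z^1$ is holomorphic
there, and equals $\log U$ for $z^1=0$. It follows that $g_{z^1\xi}=O(1)$
and $g_{\zeta\xi}=\phi+O(\eps)$.

Now multiply the first column and the first $r+1$ rows by $\eps$. As
$\eps\to0$ the resulting matrix tends to
$$
\begin{pmatrix}-a&*&0\\ 0&a\Lambda'&0\\ *&*&\phi\end{pmatrix}.
$$
Thus $\eps^{r+2}\det g\to-a^{r+1}\det\Lambda'\det\phi$. On the other hand,
$\det g$ is $\eps^{-m_i}$ times a unit. $\Box$

We shall also use the following observation.

{\bf Lemma 4.} {\it Let $d_j=1$, and let $f_j$ be non-constant on two
smooth irreducible curves $A$ and $B$. Then $F_j$ does not vanish
identically on $A\times B$, and its divisor there has a non-split
component.}

Indeed, $A\times B$ is a finite cover of $N_j\times\bar N_j$, and $D_j'$ is
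not split.

\medskip
{\bf 3. Surfaces and toric manifolds}

{\bf Proposition 3.} {\it An admissible surface $M$ with $H^1(M,\OO)=0$ is
isomorphic to $\PP^2$ or to $\PP^1\times\PP^1$.}

{\it Proof.} If $d_i=2$, then $r_i=1$ and $m_i=3$. Suppose that $d_i=1$ and
$m_i<2$. A generic leaf $A\times B$ is a product of two fibres of $f_i$,
and $\phi=0$ on it by Proposition 2. By Lemma 1 every $F_j$ with $j\ne i$
has only split zeros on $A\times B$. By Lemma 4 every $j$ with $H_j\cdot
A>0$ then has $d_j=2$, and so $m_j=3$. Such $j$ exist because $L$ is ample.
Now (2) gives $-K_M\cdot A\ge3$, whereas $-K_M\cdot A\le2$ by adjunction.

Hence $m_i\ge2$ for all $i$. By (2), $-K_M$ is ample and has degree at
least two on every curve. So $M$ is a del Pezzo surface without
$(-1)$-curves. $\Box$

{\bf Proposition 4.} {\it A projective toric manifold $M$ with a
projectively induced K\"ahler--Einstein metric is a product of projective
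spaces.}

{\it Proof.} We may assume $n\ge2$. By Matsushima's theorem [15] the
identity component of the isometry group is a maximal compact subgroup of
${\rm Aut}^0M$. So we may assume that the metric is invariant under the
compact torus $T$ of $M$. The tensor $g$ is then invariant under the
diagonal action of $T$ on $M\times\bar M$, since this holds on the diagonal.

Let $S\subset M$ be an invariant surface. It is a component of the fixed
locus of a subtorus $T_S$. For $(z,w)\in(S\times\bar S)\setminus D$ the
pairing $g$ on $T_zM\times T_w\bar M$ is $T_S$-invariant, and it is
nondegenerate by Proposition 1. Hence it is nondegenerate on the subspaces
of fixed vectors, which are $T_zS$ and $T_w\bar S$. Thus $S$ is admissible.
By Proposition 3, every curve on $S$ has non-negative self-intersection.

Let $E$ be an invariant prime divisor and $C$ an invariant curve. If
$C\not\subset E$, then $E\cdot C\ge0$. If $C\subset E$, there is an
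invariant surface $S$ meeting $E$ transversally along $C$, and $E\cdot
C=(C^2)_S\ge0$. So every invariant divisor is nef, and the nef and
pseudo-effective cones of $M$ coincide. A smooth projective toric variety
with this property is a product of projective spaces, by a theorem of
Fujino and Sato [7]. $\Box$

\medskip
{\bf 4. Threefolds}

In this section $n=3$ and the induced metric is Einstein. The inequality of
Proposition 2 can now be strict. For the manifold of complete flags in
$\mathbb{C}^3$ there are two components, both with $r_i=1$ and $m_i=2$. Our
task is to bound $m_i$ from below.

{\bf Lemma 5.} {\it If $d_i=3$, then $m_i\ge3$.}

{\it Proof.} Suppose $m_i<3$. By Lemma 3 and Proposition 2, $r_i=1$, the
leaves are products of curves, and $\phi=0$ on a generic leaf.

The generic leaves $A_c\times B_c$ are parametrized by a three-dimensional
variety $C$, the image of $D_i$ in a product of Chow varieties. After
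shrinking $C$, we may assume that it is smooth and that the normalizations
of $A_c$ and $B_c$ form smooth families. Let $I\to C$ be the fibre product
of these families, and let $\pi:I\to D_i$ be the evaluation map. By the
proof of Lemma 3, a generic point $c$ has a neighbourhood with a contact
form $\theta_C$ such that
$$
\pi^*(d_zF_i)=u\,\theta_C .
$$
Here $u$ is a holomorphic section of $\pi^*(H_i\boxtimes\bar H_i)$.

Fix such a $c$ and write $A=A_c$, $B=B_c$. A vector in $T_cC$ on which
$\theta_C$ equals one deforms $A$ by a normal vector field $X$, and
$u=XF_i$ on the leaf. So (3) and Lemma 1 show that $u$ has only split zeros
on the normalization of $A\times B$. Hence there are complements
$A^\circ,B^\circ$ of finite sets in the smooth loci of $A,B$ such that
$u\ne0$ on $A^\circ\times B^\circ$.

For $\theta=d_zF_i$ we have $\pi^*(\theta\wedge
d\theta)=u^2\,\theta_C\wedge d\theta_C$. At a point of $A^\circ\times
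B^\circ$ the kernel of $d\pi$ must therefore be tangent to the leaf. It
follows that $\pi$ is an immersion at all these points.

The curves $A_c$ cover $M$. So for all but finitely many $z\in A$ the map
from $T_cC$ to the normal space of $A$ at $z$ is onto, and its kernel is a
line $\ell(z)$. Define $\ell'(w)$ for $w\in B$ in the same way. Both lines
lie in the plane $\ker\theta_C$, because $d_zF_i=-d_wF_i$ on $D_i$. If
$\ell(z)=\ell'(w)$, then $\pi$ is not an immersion at $(c,z,w)$. Thus the
rational maps $\ell$ and $\ell'$ from $A$ and $B$ to
$\PP(\ker\theta_C)=\PP^1$ have disjoint images after finitely many points
are removed. One of them, say $\ell$, must be constant.

We obtain a line field on $C$ along which the curve $A_c$ does not move.
Along an integral curve of this field the curves $B_c$ do move, and they
sweep out a surface $S$ with $A\times S\subset D_i$. By Lemma 2, $f_i$
contracts $A$. Since $A$ passes through a generic point of $M$, this
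contradicts $d_i=3$. $\Box$

In Lemmas 6--8 we assume that $m_j\le2$ for all $j$. By Lemma 5 this
implies $d_j\le2$ for all $j$.

Let $d_i=2$, so that $r_i=1$. For generic $(x,y)\in D_i'$ the leaf is the
product of the curves $A_x=f_i^{-1}(x)$ and $B_y=f_i^{-1}(y)$, and $\phi=0$
on it. Call $j$ {\it horizontal} if $H_j\cdot A_x>0$. Horizontal indices
exist, since $L$ is ample. By Lemma 1 the zeros of a horizontal $F_j$ on the
leaf are curves $\{p\}\times B_y$ and $A_x\times\{p'\}$, and both kinds
occur. We call $p$ and $p'$ the {\it roots} of $F_j$. They are algebraic
functions of $(x,y)\in D_i'$. The other $F_j$ with $j\ne i$ have no zeros on
the leaf.

{\bf Lemma 6.} {\it Let $d_i=2$ and let $j$ be horizontal. Then $d_j=2$.
Each root $p$ of $F_j$ is simple, and it moves along $A_x$ when $y$ varies
with $x$ fixed. The mirror statement holds for $p'$. Moreover, no component
of $D$ has $d_l=1$.}

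{\it Proof.} Suppose that $p=p(x)$ does not move. As $y$ varies, the curves
$B_y$ sweep out a component $S(x)$ of the slice of $D_i$ over $x$, and
$S(x)\subset D_j^{p(x)}$. If $f_j(p(x))$ were constant along a curve of
points $x$, then $S(x)$ would be constant along that curve, because a slice
has finitely many components. This contradicts Lemma 2. So $f_j(p(x))$
depends on two parameters and is a generic point of $N_j$. Then $S(x)$ is a
component of generic slices of both $D_i$ and $D_j$. By Lemma 2 the classes
$H_i$ and $H_j$ are proportional, which is impossible for horizontal $j$.

Thus $p$ moves, and so it is a generic point of $M$. The curve $f_j(B_y)$
lies in the slice of $D_j'$ over $f_j(p)$. Hence $d_j=2$, and this curve is a
component of the slice. For generic $w\in B_y$ the point $(f_j(p),f_j(w))$
is therefore generic in $D_j'$, and the Levi form of $D_j'$ is non-zero
there.

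Let $v\ne0$ be the image under $df_j$ of a tangent vector to $A_x$ at $p$.
If $p$ were a multiple root, the derivative of $F_j$ along $v$ would vanish
on $\{f_j(p)\}\times f_j(B_y)$. Differentiating along $f_j(B_y)$, we would
find that the Levi form is zero. So $p$ is simple.

Finally, suppose $d_l=1$. By what has been proved, $f_l$ is constant on
generic fibres of both $f_i$ and $f_j$. The fibres of $f_j$ through generic
points of $B_y$ sweep out a component $S$ of $D_j^p$, which therefore lies
in one fibre of $f_l$. By Lemma 2, $f_j$ contracts the generic fibre of
$f_l$. This contradicts $d_j=2$. $\Box$

{\bf Lemma 7.} {\it If $d_i=2$, then $m_i=2$.}

{\it Proof.} Fix a generic point of $D_i'$, a horizontal $j$, and roots $p$
and $p'$ of $F_j$. Take coordinates $(x^1,x^2,\zeta)$ centred at $p$ and
$(y^1,y^2,\xi)$ centred at $p'$, with $x$ and $y$ pulled back from the base.
Put $t=F_i(x,y)$ and $a=a_i$. We may assume that $dt=dx^1+dy^1$ at the
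origin. Then $\Lambda=t_{x^2y^2}(0)\ne0$. Let
$$
\psi=\Phi-a\log t=\sum_{l\ne i}a_l\log F_l .
$$

Evaluate $g$ at $x^1=\eps$, $x^2=y^1=y^2=0$, with $\zeta,\xi$ small and
non-zero. The $(x,y)$-block of $g$ has determinant
$-a^2\Lambda\eps^{-3}(1+O(\eps))$. Its inverse has the entry
$\eps/(a\Lambda)+O(\eps^2)$ in position $(2,2)$, and the other entries are
$O(\eps^2)$. Also $\psi_{\zeta\xi}=0$ for $\eps=0$. Taking the Schur
complement, we get
\begin{equation}
\det g=-a^2\Lambda\,\chi\,\eps^{-2}+O(\eps^{-1}),\qquad
\chi=\psi_{x^1\zeta\xi}-\frac{\psi_{\zeta y^2}\,\psi_{x^2\xi}}{a\Lambda}.
\end{equation}
Here $\chi$ is a function of $(\zeta,\xi)$, taken at $x=y=0$. We must show
that it is not identically zero.

Let $\zeta=\zeta_0(x,y)$ and $\xi=\xi_0(x,y)$ be the equations of the two
roots, extended arbitrarily off $D_i'$. Put $P=\zeta-\zeta_0$ and
$R=\xi-\xi_0$. By Lemma 6 the numbers
$$
\zeta'=\frac{\p\zeta_0}{\p y^2}(0),\qquad \xi'=\frac{\p\xi_0}{\p x^2}(0)
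$$
are non-zero. All roots are simple, and roots that coincide at our generic
point coincide nearby. So near the origin each $F_l$ with $l\ne i$ is a unit
times
$$
P^{\alpha_l}R^{\beta_l}+c_l\,t ,
$$
where $\alpha_l,\beta_l\in\{0,1\}$ and $c_l$ is holomorphic. For $l=j$ we have
$\alpha_l=\beta_l=1$. Hence the sums $a'=\sum a_l\alpha_l$ and $a''=\sum
a_l\beta_l$ are positive. Up to holomorphic terms,
$$
\psi_{\zeta y^2}=a'\zeta'\zeta^{-2},\qquad \psi_{x^2\xi}=a''\xi'\xi^{-2}.
$$
Therefore the coefficient of $\zeta^{-2}\xi^{-2}$ in $\chi$ is
\begin{equation}
\sum_{\alpha_l=\beta_l=1}a_lc_l(0)-\frac{a'a''}{a}\,\frac{\zeta'\xi'}{\Lambda}.
\end{equation}

It remains to find $c_l(0)$ when $\alpha_l=\beta_l=1$. For a function $G$
consider the bordered determinant
$$
\mathcal{B}(G)=\det\begin{pmatrix}G&G_w\\ G_z&G_{zw}\end{pmatrix}
=G^4\det g(G).
$$
Since $d_l\le2$, we have $\mathcal{B}(F_l)=0$. Multiplying $G$ by a unit
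multiplies $\mathcal{B}(G)$ on $\{G=0\}$ by the fourth power of that unit.
So $\mathcal{B}(G)$ vanishes at the origin for $G=PR+c_lt$. At the origin
$dG=c_l(0)(dx^1+dy^1)$, and
$$
\begin{pmatrix}G_{\zeta\xi}&G_{\zeta y^2}\\ G_{x^2\xi}&G_{x^2y^2}\end{pmatrix}
=\begin{pmatrix}1&R_{y^2}\\
P_{x^2}&P_{x^2}R_{y^2}+\zeta'\xi'+c_l(0)\Lambda\end{pmatrix}.
$$
Hence $c_l(0)^2\,(\zeta'\xi'+c_l(0)\Lambda)=0$, so $c_l(0)$ is either $0$ or
$-\zeta'\xi'/\Lambda$. As all the weights are positive, (5) is a strictly
negative multiple of $\zeta'\xi'/\Lambda$. Thus $\chi\ne0$, and $m_i=2$ by
(4). $\Box$

{\bf Lemma 8.} {\it If $d_i=1$, then $m_i=2$.}

{\it Proof.} By Lemma 6, $d_l=1$ for all $l$. A generic leaf is a product
$A\times B$ of two smooth surfaces, both fibres of $f_i$. By Proposition 2
it is enough to show that $\phi=\sum_{l\ne i}a_lg(F_l)$ has non-zero
determinant on it.

Choose $j$ such that $f_j$ is not constant on $A$. Let $A\to\Gamma$ and
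$B\to\Gamma'$ be the Stein factorizations of $f_j$. Write
$\phi=\phi_1+\phi_2$, where $\phi_1$ collects the terms with $H_i\cdot
H_j\cdot H_l=0$. Then $\phi_1$ is pulled back from $\Gamma\times\Gamma'$. It
contains the term $l=j$, so by Lemma 1 it has a double pole along a
non-split curve $Z\subset\Gamma\times\Gamma'$. The sum $\phi_2$ is not empty,
because $H_i\cdot H_j\cdot L>0$.

Let $A'\times B'$ be the fibre over a generic point of $Z$. Lemma 4 applies
on it to each $F_l$ occurring in $\phi_2$. So $\phi_2$ is regular at a
generic point of $A'\times B'$, and by Lemma 1 its restriction to $A'\times
B'$ is non-zero. In coordinates adapted to the two fibrations, $\phi_1$ has
a single non-zero entry. The cofactor of this entry in $\det\phi$ is the
restriction of $\phi_2$ to the fibres. Hence $\det\phi$ has a double pole
over $Z$, and it is not identically zero. $\Box$

We now quote three facts from the classification of smooth Fano threefolds
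([11], [16]).

(a) If $-K_M$ is divisible by $3$, then $M$ is the quadric.

(b) If $(-K_M)^3\ge54$, then $M$ is the quadric, $\PP^3$,
$\PP^1\times\PP^2$, the blow-up of $\PP^3$ at a point or along a line, or
$\PP(\OO\oplus\OO(2))$ over $\PP^2$.

(c) If $-K_M$ is divisible by $2$ and the Picard number is at least two,
then $M$ is the manifold of complete flags in $\mathbb{C}^3$,
$(\PP^1)^3$, or the blow-up of $\PP^3$ at a point.

All these threefolds, except the quadric and the manifold of complete
flags, are toric.

{\bf Proposition 5.} {\it A compact threefold with a projectively induced
K\"ahler--Einstein metric is the quadric, the manifold of complete flags in
$\mathbb{C}^3$, or a product of projective spaces.}

{\it Proof.} Suppose first that $m_i\ge3$ for some $i$. Then $d_i\ge2$ by
Proposition 2 and Lemma 3. By (2), $-K_M=3H+G$ with $H=H_i$ and $G$ nef.
Hence
$$
(-K_M)^3\ge27\,(H^3+H^2\cdot G).
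$$
If $d_i=2$, then $H^2$ is a positive integral multiple of the generic fibre
of $f_i$, on which $G$ and $-K_M$ have degree two. So $H^2\cdot G\ge2$. If
$d_i=3$, then $H$ is nef and big. In this case $H^3\ge1$, and either
$H^2\cdot G\ge1$ or $G$ is numerically trivial. Thus (a) or (b) applies.

Suppose now that $m_i\le2$ for all $i$. By Lemma 5 no $H_i$ is ample, so the
Picard number is at least two. By Lemmas 7 and 8 all $m_i$ are equal to
two. So (c) applies.

In both cases the toric threefolds on the lists are dealt with by
Proposition 4. $\Box$

A Fano curve is $\PP^1$. So Propositions 1, 3, 4 and 5 show that $M$ is a
flag manifold whenever it is toric or has dimension at most three. By the
theorem of Bando and Mabuchi [2], two K\"ahler--Einstein metrics on a Fano
manifold with the same Einstein constant differ by an automorphism. Hence
the induced metric is the homogeneous one, and we arrive at the following

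{\bf Theorem.} {\it Let $M$ be a compact connected complex manifold with a
K\"ahler--Einstein metric induced by a holomorphic immersion into $\PP^N$.

(i) If $M$ is toric, then it is a product of projective spaces.

(ii) If $\dim M\le3$, then $M$ is a product of projective spaces, the
three-dimensional quadric, or the manifold of complete flags in
$\mathbb{C}^3$.

In both cases $M$ is a flag manifold and the metric is homogeneous.}

{\it Remark.} Hulin [9] showed that a germ of an Einstein complex
submanifold of $\PP^N$ extends to a complete immersed one. If the Einstein
constant is positive, the extension is compact by Myers' theorem. So part
(ii) also classifies the germs of dimension at most three with positive
Einstein constant.

Sections 1 and 2 hold in every dimension. To continue in the same way for
$n\ge4$, one would need lower bounds for $m_i$ when $\phi$ is degenerate on
leaves of higher dimension. We have not obtained such bounds.

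\medskip
{\bf References}

\noindent 1. Arezzo, C., Loi, A. and Zuddas, F.: On homothetic balanced
metrics, {\it Ann. Global Anal. Geom.} {\bf 41} (2012), 473--491.

\noindent 2. Bando, S. and Mabuchi, T.: Uniqueness of Einstein K\"ahler
metrics modulo connected group actions, in {\it Algebraic Geometry, Sendai
1985}, Adv. Stud. Pure Math. 10, North-Holland, 1987, 11--40.

\noindent 3. Bochner, S.: Curvature in Hermitian metric, {\it Bull. Amer.
Math. Soc.} {\bf 53} (1947), 179--195.

\noindent 4. Calabi, E.: Isometric imbedding of complex manifolds, {\it
Ann. of Math.} {\bf 58} (1953), 1--23.

\noindent 5. Chern, S.-S.: Einstein hypersurfaces in a K\"ahlerian manifold
of constant holomorphic curvature, {\it J. Differential Geom.} {\bf 1}
(1967), 21--31.

\noindent 6. Di Scala, A. J. and Sombra, M.: K\"ahler--Einstein toric
submanifolds of the projective space, preprint, 2025.

\noindent 7. Fujino, O. and Sato, H.: Smooth projective toric varieties
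whose nontrivial nef line bundles are big, {\it Proc. Japan Acad. Ser. A}
{\bf 85} (2009), 89--94.

\noindent 8. Hano, J.: Einstein complete intersections in complex
projective space, {\it Math. Ann.} {\bf 216} (1975), 197--208.

\noindent 9. Hulin, D.: Sous-vari\'et\'es complexes d'Einstein de l'espace
projectif, {\it Bull. Soc. Math. France} {\bf 124} (1996), 277--298.

\noindent 10. Hulin, D.: K\"ahler--Einstein metrics and projective
embeddings, {\it J. Geom. Anal.} {\bf 10} (2000), 525--528.

\noindent 11. Iskovskikh, V. A. and Prokhorov, Yu. G.: {\it Fano
Varieties}, Encyclopaedia Math. Sci. 47, Springer, Berlin, 1999.

\noindent 12. Karabegov, A. V.: On Fedosov's approach to deformation
quantization with separation of variables, Mannheimer Manuskripte 240, 1999.

\noindent 13. Loi, A. and Zedda, M.: {\it K\"ahler Immersions of K\"ahler
Manifolds into Complex Space Forms}, Lect. Notes Unione Mat. Ital. 23,
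Springer, 2018.

\noindent 14. Manno, G. and Salis, F.: $\mathbb{T}^n$-invariant
K\"ahler--Einstein manifolds immersed in complex projective spaces,
preprint, 2024.

\noindent 15. Matsushima, Y.: Sur la structure du groupe
d'hom\'eomorphismes analytiques d'une certaine vari\'et\'e k\"ahl\'erienne,
{\it Nagoya Math. J.} {\bf 11} (1957), 145--150.

\noindent 16. Mori, S. and Mukai, S.: Classification of Fano 3-folds with
$B_2\ge2$, {\it Manuscripta Math.} {\bf 36} (1981), 147--162; erratum,
{\bf 110} (2003), 407.

\noindent 17. Smyth, B.: Differential geometry of complex hypersurfaces,
{\it Ann. of Math.} {\bf 85} (1967), 246--266.

\noindent 18. Takeuchi, M.: Homogeneous K\"ahler submanifolds in complex
projective spaces, {\it Japan. J. Math.} {\bf 4} (1978), 171--219.

\noindent 19. Tsukada, K.: Einstein K\"ahler submanifolds with codimension
2 in a complex space form, {\it Math. Ann.} {\bf 274} (1986), 503--516.
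\end{document}
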